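\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}

\title{Counting the large facets of a $4$-polytope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For each $s\geq 3$ we show that the maximum number of facets with at least $s$ vertices in a convex $4$-polytope with $n$ vertices is $n^{k/(k-1)+o(1)}$, where $k=\lceil s/2\rceil$.

The case $s=5$ proves Erickson's conjecture that $4$-polytopes have subquadratically many non-simplicial facets, and shows that the exponent $3/2$ attained by Nevo, Santos and Wilson is optimal. For facets which are cubes we obtain the stronger bound $n^{5/4+o(1)}$. This answers a question of Avvakumov and Hubard for convex cubulations of the $3$-sphere.
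\end{abstract}

\maketitle

\section{Introduction.}

A convex $4$-polytope with $n$ vertices has $O(n^2)$ facets \cite{mcmullen}. Cyclic polytopes attain this bound, and all their facets are tetrahedra. In this paper we ask how many facets can be larger than a tetrahedron.

The question first arose for cubes. Kalai proposed an upper bound theorem for cubical spheres \cite[Conjecture 4.2]{bbc}, which would give $O(n\log n)$ facets in the $3$-sphere. Joswig and Ziegler \cite{jz} built cubical $4$-polytopes with $\Theta(n\log n)$ facets and disproved the exact form of the conjecture. Avvakumov and Hubard \cite{ah} then found cubical $3$-spheres with $\Omega(n^{5/4})$ facets. They asked for a subquadratic upper bound, and pointed out that none was known even for convex polytopes.

For general facets the problem was posed by Erickson \cite{erickson}. He conjectured that neither $4$-polytopes nor polyhedral $3$-spheres can have $\Omega(n^2)$ non-simplicial facets, see \cite{nsw}. Nevo, Santos and Wilson \cite{nsw} refuted this for spheres. For polytopes they constructed examples with $\Theta(n^{3/2})$ bipyramids and left the conjecture open. We determine the exponent for facets of every size.

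\begin{theorem}\label{theorem:main}
Fix $s\geq 3$ and let $k=\lceil s/2\rceil$. The maximum number of facets with at least $s$ vertices in a convex $4$-polytope with at most $n$ vertices is $n^{k/(k-1)+o(1)}$.
\end{theorem}

So the maximum number of non-simplicial facets is $n^{3/2+o(1)}$. For cubes Theorem~\ref{theorem:main} gives the exponent $4/3$, which their flat square faces allow us to lower.

\begin{theorem}\label{theorem:cubes}
A convex $4$-polytope with $n$ vertices has at most $n^{5/4+o(1)}$ facets which are combinatorial cubes. In particular, this bounds the number of facets of a cubical $4$-polytope.
\end{theorem}

We do not claim that $5/4$ is optimal: for cubical $4$-polytopes the best lower bound we know is still $\Omega(n\log n)$. Our proofs give no explicit rate for the $o(1)$ terms, and they do not apply to shellable spheres or in higher dimensions.

The idea is to choose $k$ vertices in each facet, any two of which identify the facet, and then to cut the set of facets into smaller and smaller pieces. We show that this can be done so that, in the sense of entropy, each cut separates the facets around at most one of the $k$ vertices. There are two geometric steps. First, vertices whose facets are separated by such cuts must line up along a convex curve, Lemma~\ref{lemma:ruler}. Second, among the positions of a facet along three such curves, two must be dependent, Lemma~\ref{lemma:three}. This is proved by comparing the linking signs of segments in $3$-space.

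We begin with the lower bound, which shows what the hierarchy of cuts looks like. It iterates an idea of K\'arolyi and Solymosi \cite{ks}, who placed copies of a thin configuration of triangles around a common axis. The case $k=2$ is covered by cyclic polytopes.

\begin{proposition}\label{proposition:lower}
For all $k\geq 3$ and $m\geq 2$ there is a $4$-polytope with $2km^{k-1}$ vertices which has at least $m^k$ facets with $2k$ vertices.
\end{proposition}

\begin{proof}
Take a convex polygon in $\R^2$ with corners $p_1,\ldots,p_k$. For each $t$ choose affine coordinates $(a_t,y_t)$ with origin $p_t$ such that $a_t>1$ at the other corners. Choose positive numbers $\delta\ll\eta_1\ll\epsilon_1\ll\dots\ll\eta_k\ll\epsilon_k$, and then $\kappa_1\ll\dots\ll\kappa_k$. For $i\in\{1,\ldots,m\}^k$ define affine functions of $(p,z)\in\R^2\times\R$ by
\[
b^i_t=z-\sum_{u>t}i_u\epsilon_ua_u-\eta_ty_t,\qquad
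L_i=\sum_t\kappa_t\bigl(2i_tb^i_t-i_t^2\epsilon_ta_t\bigr).
\]
For $\theta\in\{0,1\}$ let $v=v(i,t,\theta)$ be the point of the plane $z=\theta\delta+\sum_u i_u\epsilon_ua_u$ where $a_t=b^i_t=0$. Its projection to $\R^2$ solves $a_t=0$ and $\eta_ty_t=\theta\delta+\sum_{u<t}i_u\epsilon_ua_u$, so it is unique and close to $p_t$. Neither $v$ nor $L_i(v)$ depends on $i_t$. Let $P$ be the convex hull of the $2km^{k-1}$ points $(v,L_i(v))$.

We claim that $L_j(v)\leq L_i(v)$, with equality only if $j_u=i_u$ for all $u\neq t$. Let $u$ be the largest index where $i$ and $j$ differ. If $u=t$, then replacing $j_t$ by $i_t$ does not change $L_j(v)$. So assume $u\neq t$. In $L_i(v)-L_j(v)$ the terms after $u$ cancel, and term $u$ equals
\[
\kappa_u\bigl((i_u-j_u)^2\epsilon_ua_u+2(i_u-j_u)r\bigr),\qquad r=b^i_u-i_u\epsilon_ua_u .
\]
Since $|r|\ll\epsilon_u$, this is at least $\kappa_u\epsilon_u/2$ and dominates the earlier terms.

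Hence the graph of $L_i$ supports $P$ and contains exactly the lifts of the $2k$ points $v(i,t,\theta)$. They span a $3$-space. All of them are vertices, because the two with a given $t$ are the only ones that minimize $a_t$.
\end{proof}

\section{Proof of the main results.}

We place our polytopes in the hyperplane $\{1\}\times\R^4$ of $V=\R^5$. We identify a facet $F$ with a linear functional on $V$ which vanishes on $F$ and is positive on the rest of the polytope.

\subsection{Families and dimensions.}

To suppress factors $n^{o(1)}$ we use the language of coarse dimension \cite{hrushovski}, together with the standard splitting into uniform parts \cite{anstv}.

A \emph{family} $\F$ is a sequence, indexed by infinitely many $n$, of nonempty sets $\F_n$ of facets of $4$-polytopes with at most $n$ vertices. A \emph{subfamily} consists of nonempty subsets $\G_n\subseteq\F_n$ along a subsequence. It is \emph{large} if $|\G_n|\geq n^{-o(1)}|\F_n|$. A property holds for \emph{almost all} facets if those which fail it contain no large subfamily.

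A \emph{variable} is a function on each $\F_n$. The identity variable is denoted by $F$, and a \emph{vertex variable} picks a vertex of each facet. A variable $U$ is \emph{uniform} of \emph{dimension} $h(U)$ if it takes at most $n^{h(U)+o(1)}$ values and each fiber has at most $n^{-h(U)+o(1)}|\F_n|$ elements. This property, and the value $h(U)$, pass to large subfamilies.

Given countably many variables, sort the facets by the dyadic sizes of their fibers under the first few of them, letting the number of variables grow slowly with $n$. This splits $\F_n$ into $n^{o(1)}$ \emph{uniform parts}. On any large choice of parts all the variables are uniform along a subsequence. So, passing to a large subfamily, we always assume that the variables under discussion and their finite tuples are uniform.

For a uniformly random facet, the Shannon entropy of $U$ is $H(U)=(h(U)+o(1))\log n$. Thus $h$ and $h(U|W)=h(U,W)-h(W)$ obey the usual entropy inequalities. We call $U$ \emph{nontrivial} if $h(U)>0$, and we say that $W$ \emph{determines} $U$ if $h(U|W)=0$. If $W$ determines $F$, then its fibers have size $n^{o(1)}$, so it determines $F$ on every subfamily. We will often use the following observation.
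\begin{itemize}
\item[$(*)$] Suppose that $W$ determines none of $U_1,\ldots,U_r$, and fix $K$. Then every large subfamily contains, for large $n$, a set of $K$ facets on which $W$ is constant and each $U_i$ is injective.
\end{itemize}
Indeed, take the largest fiber of $W$ in the subfamily. Each value of $U_i$ occupies a vanishing fraction of it, so we can choose the facets greedily.

\subsection{Proof of Theorems~\ref{theorem:main} and~\ref{theorem:cubes} assuming an entropy inequality.}

\begin{proposition}\label{proposition:entropy}
Let $Y_1,\ldots,Y_k$ be vertex variables, any two of which determine $F$. Then
\[
h(F|Y_1)+\dots+h(F|Y_k)\leq h(F).
\]
\end{proposition}

Since $h(F|Y_j)\geq h(F)-1$, for $k\geq2$ this gives $h(F)\leq k/(k-1)$. For cubes we also need the next lemma, which is proved in Section~\ref{section:ruler}.

\begin{lemma}\label{lemma:edges}
Suppose that the variables $Y,Y'$ pick two different edges of a common $2$-face of each facet. Then one of them determines $F$.
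\end{lemma}

To prove Theorem~\ref{theorem:main} it suffices to show that $h(F)\leq k/(k-1)$ for every family of facets with at least $2k-1$ vertices. Pick distinct vertices $Y_1,\ldots,Y_{2k-1}$ of each facet. Call a pair $\{a,b\}$ \emph{heavy} if $(Y_a,Y_b)$ does not determine $F$.

The heavy pairs are disjoint. To see this, fix distinct $a,b,c$ and a vertex $v$. The facets with $Y_a=v$ correspond to $2$-faces of the vertex figure of $v$. Inside each of these faces draw an arc between the images of $Y_b$ and $Y_c$. We get a planar multigraph. Its multiplicities are at most two, since three vertices lie in at most two facets. So it has at most six times as many edges as vertices. Summing over $v$ gives $h(F)\leq\max\{h(Y_a,Y_b),h(Y_a,Y_c)\}$.

Hence some $k$ of the variables contain no heavy pair, and Proposition~\ref{proposition:entropy} applies to them. Together with Proposition~\ref{proposition:lower}, this proves Theorem~\ref{theorem:main}.

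For Theorem~\ref{theorem:cubes}, identify each facet with the standard cube, which gives eight vertex variables. Two non-adjacent vertices lie in at most two facets, so the heavy pairs are edges of the cube. By Lemma~\ref{lemma:edges} each of the six squares contains at most one of them. Thus there are at most three, and Proposition~\ref{proposition:entropy} applies with $k=5$.

\subsection{Required lemmas.}

\begin{definition}
A variable $D$ is \emph{$\eta$-separated} if there is a variable $w$ with at most $n^\eta$ values, all in $V$, such that $F(w(F))<0$ for every $F$, and $G(w(F))>0$ whenever $D(G)\neq D(F)$. A variable $Y$ is \emph{spread} if for every $\eta>0$ some large subfamily has an $\eta$-separated variable which $Y$ does not determine.
\end{definition}

\begin{lemma}\label{lemma:caps}
If $h(F)>0$, then for every $\eta>0$ some large subfamily has a nontrivial $\eta$-separated variable.
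\end{lemma}

\begin{proof}
Let $\gamma=\min\{\eta/5,h(F)/2\}$ and $r=\lceil n^\gamma\rceil$. The \emph{caps} $\{F\in\F_n:F(w)<0\}$, $w\in V$, have VC-dimension at most $5$. By the $\epsilon$-net theorem \cite{hw} there is a set $S$ of at most $r$ facets such that every cap missing $S$ has density $O(\log r/r)$.

The cone on which all members of $S$ are non-negative has $O(r^4)$ generators. For $F\notin S$ it contains a point just beyond $F$, so $F$ lies in the cap of some generator. Pass to a large subfamily on which the number of such generators is between $q$ and $2q$. Keep each generator independently with probability $1/(2q)$. With probability bounded below, a given facet then lies in exactly one remaining cap. So for some outcome these facets form a large subfamily. On it, let $D(F)$ be the generator of this cap, and let $w(F)$ be $D(F)$ plus a small positive multiple of an interior point of the polytope. The bound on the caps gives $h(D)\geq\gamma$.
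\end{proof}

The next definition records what we need from a convex curve on which all the facets rest. One should think of $t(F)$ as the place where $F$ touches the curve, and of $\ell_m$ as the tangent line at $m$.

\begin{definition}[Ruler]
A \emph{ruler} $R$ consists of a real variable $t$, integers $L=L_n\to\infty$ with $L\leq\log n$, and the following data for each $n$.
\begin{itemize}
\item Nested partitions of an interval into \emph{windows} of levels $0,\ldots,L$. There is one window of level $0$, and a window of level $j$ contains at most $2n^{(j'-j)/L}$ windows of level $j'>j$. Each $t(F)$ is interior to one window of each level. The endpoints of these windows are the \emph{marks} of $F$.
\item An affine map $\ell_m:\R\to V$ for every mark $m$.
\end{itemize}
We require two properties.
\begin{itemize}
\item[(I)] For every facet $G$ of the family and every mark $m$ of any facet, the affine function $G\circ\ell_m$ is positive at $m$ and negative at $t(G)$.
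\item[(II)] If $a,b,c$ are marks of one facet, then the sign of $G(\ell_a(b)-\ell_c(b))$ is the same for all facets $G$ of the family. It is non-negative if $a$ lies weakly between $c$ and $b$.
\end{itemize}
\end{definition}

A ruler restricts to every subfamily. For rational $\sigma\in[0,1]$, the \emph{reading} $R_\sigma(F)$ is the window of level $\lfloor\sigma L\rfloor$ containing $t(F)$. The function $\sigma\mapsto h(R_\sigma)$ is monotone, $1$-Lipschitz and zero at $0$. So a ruler with a nontrivial reading has nontrivial readings of arbitrarily small dimension. We call such a ruler \emph{nontrivial}. A variable $Y$ \emph{carries} $R$ if $R$ is nontrivial and $t$ is a function of $Y$.

\begin{lemma}\label{lemma:witness}
Suppose that $h(R_\sigma)<h(R_\tau)$. Then almost every $F$ has a \emph{witness}: a vector $w$, depending only on $R_\tau(F)$, such that $G(w)<0$ if $R_\tau(G)=R_\tau(F)$ and $G(w)>0$ if $R_\sigma(G)\neq R_\sigma(F)$.
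\end{lemma}

\begin{proof}
Fix a facet $G_0$, and write $R_\tau(F)=[a,b]\subseteq[a',b']=R_\sigma(F)$. By (II) the affine function $G_0\circ(\ell_{a'}-\ell_{b'})$ is non-negative at $a'$ and non-positive at $b'$. Choose a zero $p\in[a',b']$ depending only on this window. By $(*)$, almost all $F$ have $p\notin[a,b]$. By symmetry assume $p>b$. Then
\[
G_0(\ell_a(b))\geq G_0(\ell_{a'}(b))\geq G_0(\ell_{b'}(b)).
\]
Take $w=\ell_a(b)$. By (I), $G(w)$ is negative if $a<t(G)<b$ and positive if $t(G)<a$. If $t(G)>b'$, then (II) and (I) give $G(w)\geq G(\ell_{b'}(b))>0$.
\end{proof}

For nontrivial rulers write $R\succeq S$ if every nontrivial reading of $R$ determines some nontrivial reading of $S$. This relation is reflexive and transitive. The two geometric lemmas below are proved in Sections~\ref{section:ruler} and~\ref{section:three}.

\begin{lemma}\label{lemma:ruler}
A nontrivial spread vertex variable carries a ruler on some large subfamily.
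\end{lemma}

\begin{lemma}\label{lemma:three}
Among any three nontrivial rulers on a family, two are comparable under $\succeq$.
\end{lemma}

\subsection{Proof of Proposition~\ref{proposition:entropy}.}

We prove by induction on $k$ that
\begin{equation}\label{equation:claim}
h(A|Y_1)+\dots+h(A|Y_k)\leq h(A)
\end{equation}
whenever $A$ is either $F$ or a reading of a ruler. This is clear for $k\leq1$.

{\bf An extremal family.} Suppose that \eqref{equation:claim} fails. For a small fixed $\epsilon>0$, the quantity
\[
\Psi=\frac1{\log n}\Bigl(\sum_jH(A|Y_j)-H(A)-\epsilon H(F)\Bigr)
\]
has a positive limit. Replace each $\F_n$ by a nonempty subset maximizing $\Psi$. Averaging over the $n^{o(1)}$ uniform parts changes $\Psi$ by $o(1)$, and $\Psi$ is bounded. So on some large choice of parts $\Psi$ is within $o(1)$ of the maximum, and we pass to it. The same then holds on all its large subfamilies.

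For any variable $D$, the average of $\Psi$ over the fibers of $D$ is at most the maximum. Therefore
\[
\sum_j\bigl(h(A|Y_j)-h(A|Y_j,D)\bigr)\geq h(A)-h(A|D)+\epsilon h(D).
\]
This has two consequences on every large subfamily.
\begin{itemize}
\item[(a)] No nontrivial variable is determined by each of $Y_1,\ldots,Y_k$. The left side would be zero.
\item[(b)] No nontrivial reading of a ruler is determined both by $A$ and by some $Y_j$. The right side would be $(1+\epsilon)h(D)$. The left side would be $\sum_i h(D|Y_i)$, where term $j$ vanishes, and this is at most $h(D)$ by induction.
\end{itemize}
Since $\Psi$ has a positive limit, $A$ is nontrivial, and hence so is $F$. Every $Y_j$ is nontrivial as well. Otherwise each of the others would determine $F$, and \eqref{equation:claim} would hold.

{\bf Finding a cut.} Pass to a large subfamily on which as many $Y_j$ as possible carry rulers, and fix one ruler for each of them. By Lemma~\ref{lemma:ruler} the remaining $Y_j$ are not spread. So for some $\eta>0$ each of the remaining $Y_j$ determines every $\eta$-separated variable on every large subfamily. By Lemma~\ref{lemma:caps} and (a), at least one $Y_j$ carries a ruler.

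If $A=F$, a nontrivial reading of that ruler contradicts (b). So let $A$ be a reading of a ruler $X$, and let $S$ be the ruler carried by some $Y_j$. If $X\succeq S$, then a reading of $S$ contradicts (b). If $S\succeq X$, then a sufficiently coarse nontrivial reading of $X$ does. Thus $X$ is incomparable with all the carried rulers. By Lemma~\ref{lemma:three} any two of these are comparable, so there is a least one, $R$.

Choose $\sigma,\tau$ with $0<h(R_\sigma)<h(R_\tau)<\eta$, and with $R_\sigma$ so coarse that it is determined by a reading of each carried ruler. Every $Y_j$ which carries a ruler determines $R_\sigma$. By Lemma~\ref{lemma:witness}, $R_\sigma$ is $\eta$-separated on a large subfamily, so the remaining $Y_j$ determine it too. This contradicts (a). \qed

\section{Proofs of Lemmas~\ref{lemma:ruler} and~\ref{lemma:edges}.}\label{section:ruler}

The following is a case of a theorem of P\'or \cite[Theorem 1.3]{por}. We include a short proof.

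\begin{lemma}\label{lemma:por}
For every $M$ there is $K_0$ with the following property. Any sequence of $K_0$ vectors in $V$, every five of which are independent, has a subsequence $w_1,\ldots,w_M$ on which some linear coordinates $f_1,\ldots,f_5$ are positive and each ratio $f_{i+1}/f_i$ grows at least $200$-fold at every step.
\end{lemma}

\begin{proof}
Given seven vectors of the sequence and $1\leq i\leq4$, let $a,b,c,d$ be those in positions $i,\ldots,i+3$. Let $[p,q]$ be the determinant of $p$, $q$ and the other three. Color the $7$-tuple by the set of $i$ for which
\[
|[a,c][b,d]|\geq200\,|[a,b][c,d]|.
\]
By Ramsey's theorem, pass to a long monochromatic subsequence. Its color contains every $i$. Indeed, fix the other three vectors at the ends of the subsequence. Modulo them, the rest have distinct slopes, and we take a long subsequence with monotone slopes. The inequality holds when one of the pairs $\{a,b\}$, $\{c,d\}$ has the smallest gap between slopes and the other is at the farther end.

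Let $u_1,\ldots,u_4$ be the first four and $v_1,\ldots,v_4$ the last four vectors of the monochromatic subsequence. The functionals $f_i(w)=\det(u_1,\ldots,u_{i-1},w,v_i,\ldots,v_4)$ are independent, as their values on the $u_j$ show. For $w$ before $w'$ in the middle of the subsequence, the inequality for $(u_i,w,w',v_i)$ says that $|f_{i+1}/f_i|$ grows at least $200$-fold from $w$ to $w'$. Finally, pass to a subsequence on which each $f_i$ has constant sign, and adjust the signs.
\end{proof}

Let $E$ be a subspace of $V$ and $B\subseteq E^*$. We call $e\in E$ \emph{stable} on $B$ if all elements of $B$ have the same sign on $e$.

\begin{lemma}\label{lemma:boxes}
Let $Y$ be spread, and fix $K$ and $\epsilon>0$. For infinitely many $n$ there are a $3$-dimensional subspace $E\subset V$, $K$ subsets of $E^*$ called \emph{boxes}, and at least $n^{-\epsilon}|\F_n|$ disjoint subsets of $\F_n$ called \emph{stars}, such that:
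\begin{itemize}
\item The vertices of the polytope have pairwise independent images in $V/E$.
\item Each vector of $E$ is stable on all but at most three boxes.
\item On each star $Y$ is constant, and each box contains the restriction of a facet of the star.
\end{itemize}
\end{lemma}

\begin{proof}
Take $K_0$ from Lemma~\ref{lemma:por} with $M=20K+1$, and put $\eta=\epsilon/(2K_0)$. On a large subfamily take an $\eta$-separated variable $D$ not determined by $Y$. Perturb its separating vectors $w$ into general position. By $(*)$, half of the subfamily can be covered by disjoint $K_0$-tuples on which $Y$ is constant and $D$ is injective. A fraction $n^{-\eta K_0}$ of them share the same list of separating vectors, and these tuples are our stars. Apply Lemma~\ref{lemma:por} to this list. Each star now contains facets $F_1,\ldots,F_M$ with $F_j(w_j)<0<F_j(w_l)$ for $l\neq j$.

Let $e_1,\ldots,e_5$ be the basis dual to the $f_i$. Fix an even $j$ and expand $F_j(w)=\sum_iF_j(e_i)f_i(w)$. Let $\beta$ index the most negative term at $w_j$. No term at $w_j$ exceeds four times its absolute value. At $w_{j-1}$ the sum is positive, so some term $\alpha$ is at least a quarter of the absolute value of term $\beta$. The same holds for some term $\gamma$ at $w_{j+1}$. The growth of the ratios forces $\alpha<\beta<\gamma$. So the values of $F_j$ on $(e_\alpha,e_\beta,e_\gamma)$ are a positive multiple of $(\xi,-1,\zeta)$, where
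\begin{equation}\label{equation:box}
\frac15\,\frac{f_\beta}{f_\alpha}(w_{j-1})<\xi<5\,\frac{f_\beta}{f_\alpha}(w_j),\qquad
\frac15\,\frac{f_\beta}{f_\gamma}(w_{j+1})<\zeta<5\,\frac{f_\beta}{f_\gamma}(w_j).
\end{equation}
There are $10K$ even indices and ten possible triples $(\alpha,\beta,\gamma)$. Keeping a constant fraction of the stars, we may assume that one triple works for the same $K$ indices in all of them. Let $E$ be the span of $e_\alpha,e_\beta,e_\gamma$, and let the boxes be the convex cones defined by \eqref{equation:box}. A small perturbation of these three vectors keeps the facets in their boxes and gives the first property.

From any box to a later one, $\xi$ increases and $\zeta$ decreases more than eightfold. If $e=c_1e_\alpha+c_2e_\beta+c_3e_\gamma$ is not stable on a box, then $e\neq0$ and $c_1\xi-c_2+c_3\zeta$ vanishes somewhere in the box. At that point two of the three terms are nonzero and have absolute values within a factor two. For each pair of terms this happens in at most one box.
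\end{proof}

\subsection{Proof of Lemma~\ref{lemma:ruler}.}

We test convexity along a binary search tree, as in \cite{prr}. Most vertices fail only a few tests, and we group together those which fail in the same way.

{\bf The lines and the windows.} Fix $L\geq2$ with $1/L<h(Y)$. Apply Lemma~\ref{lemma:boxes} with $\epsilon=1/L$ and with $K$ large in terms of $L$. Choose coordinates $(\omega,t)$ on $V/E$ such that $\omega$ is positive on the vertex $Y$ of at least half of the stars, and discard the other stars. Rescale the remaining vertices to have $\omega=1$. List them as $x_i$ in increasing order of $t_i=t(x_i)$, starting from one of the indices $0,-1,-2,-3$. Let $N$ be the largest multiple of $4$ for which $x_{N+1}$ exists.

A single vertex accounts for a vanishing fraction of the stars, because $1/L<h(Y)$. So, for a suitable starting index, a fifth of the stars have an index $i$ with $0<i<N$ and $i\equiv2\pmod4$. Call these indices \emph{active}.

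For a multiple $m$ of $4$ in $[0,N]$, let $\ell_m$ be the line through $x_m$ and $x_{m+1}$, parametrized by $t$. As a mark, $m$ stands for the number $(t_m+t_{m+1})/2$. For $2\leq r\leq r_0=\lceil\log_2n\rceil+2$, the multiples of $2^r$ cut $[0,N]$ into \emph{blocks of order $r$}. The windows of level $j$ are the blocks of order $\lceil(1-j/L)\log_2n\rceil+2$.

{\bf The tests.} The \emph{second difference} of three points $x_a,x_b,x_c$ with $a<b<c$ is the point of $[x_a,x_c]$ with parameter $t_b$, minus $x_b$. It lies in $E$, and it is nonzero since no three vertices are collinear. Every box contains the restriction of a facet through $x_b$, which is non-negative on this vector. Hence a second difference which is stable on a box is positive on it.

For an active $i$ and an order $r$, consider the following \emph{test vectors}.
\begin{itemize}
\item All second differences among $x_i$ and the points $x_m,x_{m+1}$, where $m$ ranges over the marks of $i$ and the two endpoints of its block of order $r$.
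\item All vectors $\ell_a(b)-\ell_c(b)\in E$, where $a,b,c$ are marks of $i$.
\end{itemize}
Their number is at most some $C$ depending only on $L$, and we take $K=6CL$. Call $r$ \emph{bad} for $i$ and a box if some test vector is not stable on the box. Each $r$ is bad for at most $3C$ boxes. So for each $i$ at least half of the boxes have at most $r_0/L$ bad orders. Fix a box $B$ which has this property for at least half of the stars with active index, and keep these stars.

The \emph{record} of $i$ lists its bad orders $r$, together with the parity of $\lfloor i/2^r\rfloor$ for each of them. The number of records is at most $\sum_{u\leq r_0/L}\binom{r_0}{u}2^u\leq n^{\epsilon_L}$, where $\epsilon_L\to0$ as $L\to\infty$. Keep the stars with the most common record. From each keep one facet whose restriction lies in $B$, and give it the parameter $t$ of its vertex.

{\bf Checking properties (I) and (II).} Every remaining index has an order which is not bad, so all the tests involving only its marks succeed. This gives the first part of (II). The second part follows from the positivity of the second differences among $x_a,x_{a+1},x_c,x_{c+1}$.

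For (I), let $G$ have index $i$ and let $m$ be a mark of a remaining index $i'$. Since $G$ is non-negative at $x_m$ and $x_{m+1}$, it suffices to show that $G(\ell_m(t_i))<0=G(x_i)$. If $m$ is also a mark of $i$, this is one of the tests.

Otherwise, let $r$ be the largest order at which $i$ and $i'$ lie in different blocks. These blocks have different parities and a common endpoint $v$. The records agree, so $r$ is bad for neither index. A window of $i'$ with endpoint $m$ does not contain $i$, so it lies in the block of $i'$. Thus $v$ is weakly between $i$ and $m$. The tests for $i'$ and for $i$ at order $r$ give, respectively,
\[
G(\ell_m(t_i))\leq G(\ell_v(t_i))<G(x_i).
\]

For infinitely many $n$, the facets we kept have density at least $n^{-2/L-\epsilon_L}$. Choosing one sufficiently large such $n$ for each $L$, we get a ruler on a large subfamily. Its finest reading determines $Y$, so it is nontrivial. \qed

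\subsection{Proof of Lemma~\ref{lemma:edges}.}

Suppose that neither edge determines $F$. For $\G\subseteq\F_n$ let $\nu(\G)$ be the number of values of $Y$ on $\G$ plus the number of values of $Y'$. For a small $\epsilon>0$, the ratio $|\F_n|^{1-\epsilon}/\nu(\F_n)$ is at least a positive power of $n$. Replace $\F_n$ by a subset maximizing this ratio. On large subfamilies the ratio stays maximal up to a factor $n^{o(1)}$, and still neither edge determines $F$.

No nontrivial variable $D$ on a large subfamily is determined by both edges. Otherwise, splitting into the fibers of $D$ would multiply the sum of the numerators by $n^{\epsilon h(D)+o(1)}$ and the sum of the denominators by $n^{o(1)}$. Some fiber would then beat the maximum. So by Lemma~\ref{lemma:caps} one of the edges, say $Y$, is spread.

Apply Lemma~\ref{lemma:boxes} to $Y$. On each edge which occurs choose two close interior points in general position. As before, after discarding at most half of the stars we rescale these points to have $\omega=1$. We can arrange that the pairs span disjoint intervals of the parameter $t$, and we number the edges from $0$ in this order. A second difference of these points is again positive on every box on which it is stable. Call two edges \emph{compatible} on a box if all second differences of their four points are positive on it. This relation is transitive along the order.

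For $0\leq r\leq\lceil2\log_2n\rceil$, test edge $i$ against the edges $2^r\lfloor i/2^r\rfloor$ and $2^r\lfloor i/2^r\rfloor+2^r$, when these exist and differ from $i$. Choose a box, a record and one facet from each star as above. If $i<i'$ remain, then they pass their tests against a common edge $v$ with $i<v\leq i'$, so they are compatible. By taking $K$ large and the exponent in Lemma~\ref{lemma:boxes} small, we keep a set of facets of density at least $n^{-h(F|Y')/2}$.

Some five of these facets share the edge $Y'$. Two edges lie in at most two facets, so among the five there are $G^-,G,G^+$ with different edges $Y$, in increasing order. Let $\ell$ be the line of $Y(G)$, parametrized by $t$. By compatibility, $G^\pm\circ\ell$ is negative on the parameter interval of $Y(G^\pm)$. It is non-negative on the interval of $Y(G)$. So $G^-$ and $G^+$ have different one-dimensional kernels in the linear span of $Y(G)$. But $Y(G)$ and $Y'$ are coplanar, so their linear spans share a nonzero vector, and both $G^-$ and $G^+$ vanish on it. This is a contradiction. \qed

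\section{Proof of Lemma~\ref{lemma:three}.}\label{section:three}

Suppose that $X,Y,Z$ are pairwise incomparable nontrivial rulers. We will turn a few facets into points of a $3$-space and show that their position is impossible.

{\bf A viewpoint.} Fix a facet $O$ in each $\F_n$. For each ruler, almost every $F$ has a window not containing $t(O)$, and there are $n^{o(1)}$ possibilities for the largest one. Pass to a large subfamily on which, for each ruler, this is one and the same window $J$. Properties (I) and (II) still hold for $G=O$. The windows of nontrivial readings lie in $J$, so the witnesses of Lemma~\ref{lemma:witness} for such readings are positive on $O$.

A \emph{cut} for a splitting of some facets into two parts is a vector in $\ker O$ which is positive on one part and negative on the other.

\begin{lemma}\label{lemma:cuts}
After passing to a large subfamily, each of the three rulers $R$ has a nontrivial reading $R_\tau$ with the following property. For any coarser nontrivial reading $R_\sigma$ we can keep almost all facets so that, whenever the facets in one window of $R_\sigma$ are split into two nonempty parts by an endpoint of a window of $R_\tau$, the splitting has a cut.
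\end{lemma}

\begin{proof}
By symmetry assume that $t(O)>c$, where $c$ is the right endpoint of $J$. Write $b_\sigma(F)$ for the right endpoint of $R_\sigma(F)$. We may take the splitting point to be $m=b_\tau(F_0)$, where $F_0$ is a rightmost facet of the left part. By (I), the vector $\ell_m(1)-\ell_m(0)$ is positive on the left part and negative on the right part and on $O$. So it suffices to find $w$ which is positive on the left part and on $O$, and negative on the right part. A positive combination of the two vectors is then a cut.

Case $1$: for some nontrivial $R_\tau$, a large subfamily satisfies $F(\ell_c(b_\tau(F)))>0$. Pass to it and take $w=\ell_c(m)$. Each $F\circ\ell_c$ is increasing, negative at $t(F)$ and positive at $b_\tau(F)$. This gives the signs on the two parts. The function $O\circ\ell_c$ is decreasing and positive at $c$, so $O(w)>0$.

Case $2$: there is no such reading. Take $\tau=1$. Given $\sigma$, almost all facets satisfy $F(\ell_c(b))\leq0$ for $b=b_\sigma(F)$, and we keep them. By (I), the vector $w=\ell_m(b)$ has the required signs on the two parts. We have $F_0(w)>0\geq F_0(\ell_c(b))$, and $m,b,c$ are marks of $F_0$. So (II) and (I) give $O(w)>O(\ell_c(b))>0$.
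\end{proof}

{\bf Scales.} For each $U\in\{X,Y,Z\}$ we choose nontrivial readings $U^0,\ldots,U^{51}$, each finer than the one before, and we put $C^i=(X^i,Y^i,Z^i)$. First choose $U^{51}$ so coarse that it can serve as $R_\tau$ in Lemma~\ref{lemma:cuts} and determines no nontrivial reading of the other two rulers. This is possible by incomparability. Then work downwards, making $h(C^{i-1})$ smaller than $h(U^i|W^{51})$ for all distinct rulers $U,W$. We get
\begin{equation}\label{equation:scales}
h(U^i\,|\,W^{51},C^{i-1})>0\qquad\text{for }U\neq W\text{ and }1\leq i\leq51 .
\end{equation}
Apply Lemma~\ref{lemma:cuts} with $R_\sigma=U^0$. By \eqref{equation:scales}, $(*)$ and Lemma~\ref{lemma:witness}, almost every remaining facet $F$ has the following for each $U$.
\begin{itemize}
\item A \emph{$U$-partner}, that is, a remaining facet with the same $C^{50}$ and a larger $U^{51}$.
\item Witnesses $w^i_U(F)$ for $i\leq49$, negative on the facets with the same $U^{i+1}$ as $F$ and positive on those with a different $U^i$. We scale them so that $O(w^i_U(F))=1$.
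\end{itemize}
We continue with the family of these facets. Their partners need not belong to it.

{\bf Moves.} A \emph{$W$-move of scale $i$} at $F$ is a pair of facets $F^-,F^+$ with the same $W^{51}$ and $C^{i-1}$ as $F$, such that for both rulers $U\neq W$ the window $U^i(F)$ lies strictly between $U^i(F^-)$ and $U^i(F^+)$. We label the ends so that the ruler after $W$ in the cyclic order $X,Y,Z$ increases from $F^-$ to $F^+$. The \emph{sign} of the move is $+1$ if the third ruler also increases, and $-1$ otherwise.

By \eqref{equation:scales} and $(*)$, every large subfamily has five facets which share $(W^{51},C^{i-1})$ and on which both other readings of scale $i$ are injective. By the Erd\H os--Szekeres theorem three of them form a monotone sequence, which gives a move at the middle one. So in any large subfamily almost all facets have moves of scale $i$ for all three $W$, with ends in that subfamily.

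For $i=1,3,\ldots,49$ in turn, replace the current family by a large subfamily whose facets have such moves, with ends in the family being replaced and with one common triple of signs. There are $25$ scales and $8$ triples. So four scales $i<i'<j<k$ have the same triple $(\epsilon_X,\epsilon_Y,\epsilon_Z)$. Fix a large $n$ and a facet $F$ of the last family. Every facet used below has the same $C^0$ as $F$, so the cuts of Lemma~\ref{lemma:cuts} are available.

{\bf The picture in $3$-space.} Take a point $o$ in the relative interior of $O$, and scale every other facet to have value $1$ at $o$. Restricted to $\ker O$, these facets and their convex combinations become points of a $3$-dimensional affine space. Cuts and differences of witnesses are affine functions on this space.

Let $\Pi_W$ be the zero plane of a cut at the right endpoint of $W^{51}(F)$. If $G$ is $F$ or an end of a $W$-move at $F$, then $\Pi_W$ meets the segment from $G$ to its $W$-partner in a point $\widehat G$. A partner has the same $C^{50}$, so all the signs of witnesses and of coarser cuts that we know for $G$ hold for $\widehat G$ too.

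The moves of scale $i$ at $F$ thus give segments $a\subset\Pi_X$, $b\subset\Pi_Y$, $c\subset\Pi_Z$, each directed from $\widehat{F^-}$ to $\widehat{F^+}$. The moves of scale $k$ give $a',b',c'$ in the same way. Each segment crosses the other two planes transversally. The witness $u_W=w^{49}_W(F)$ is negative on the ends of the $W$-moves and positive on the ends of the other moves.

{\bf The product of the signs is positive.} The \emph{linking sign} of two directed segments is the orientation of their four endpoints. It is symmetric in the two segments and changes when one of them is reversed.

The segments $a$ and $b$ meet the line $\Pi_X\cap\Pi_Y$ transversally, at points which are separated by $u_X-u_Y$. So they are not coplanar, and have a linking sign $\lambda_{XY}=\pm1$. The same reasoning applies while $a$ moves linearly to $a'$, or $b$ to $b'$. Hence $\lambda_{XY}$ does not depend on which of the two scales we use for either segment. Define $\lambda_{YZ}$ and $\lambda_{ZX}$ likewise.

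We claim that $b'$ and $c'$ cross $\Pi_X$ on the same side of the line of $a$. Otherwise this line meets the convex hull of $b'\cup c'$. The witness $w^i_Y(F)$ is positive on $a$ and negative on $b'$ and $c'$, so $w^i_Y(F)-u_X$ separates $a$ from the hull. The line does not meet the hull beyond an end of $a$ either. Indeed, a cut at an endpoint of $Y^i(F)$ separates this end from the hull and from the other end.

So $b'$ and $c'$ have the same linking sign with $a$ when both are directed towards increasing $X$. This means that $\epsilon_Y\lambda_{XY}=\lambda_{ZX}$. Cyclically, $\epsilon_Z\lambda_{YZ}=\lambda_{XY}$ and $\epsilon_X\lambda_{ZX}=\lambda_{YZ}$. Multiplying, we get $\epsilon_X\epsilon_Y\epsilon_Z=1$.

{\bf A positive product is impossible.} Reversing the direction of a ruler changes two of the signs, so we may assume that all three are $+1$. Then each of our moves has an \emph{upper} end, where both changing readings are larger, and a \emph{lower} end.

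From $F$ go to the lower end of its $X$-move of scale $k$. From there go to the upper end $G$ of a $Z$-move of scale $j$. From $G$ go to the lower end $G'$ of a $Y$-move of scale $i'$. These moves exist by the order in which we passed to subfamilies. Both $G$ and $G'$ have the same $C^{i+1}$ as $F$, a larger $Y^j$ and a smaller $Z^k$. They lie on opposite sides of $\Pi_X$, so the segment $GG'$ meets $\Pi_X$ in a point $q$. Exchanging upper and lower ends throughout gives a point $q'\in\Pi_X$.

Let $a^-,a^+$ be the lower and upper ends of $a$, and let $f=\widehat F\in\Pi_X$. The rulers $Y$ and $Z$ order our five points of $\Pi_X$ as
\[
a^-,\ q',\ f,\ q,\ a^+\qquad\text{and}\qquad a^-,\ q,\ f,\ q',\ a^+,
\]
and in both lists each initial part is strictly separated from the rest by a cut. The witnesses give two more facts.
\begin{itemize}
\item The segments $a$ and $qq'$ are disjoint, being separated by $w^i_Y(F)-u_X$.
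\item The point $q$ is outside the triangle $a^-fa^+$, being separated from it by $w^{49}_Y(G)-u_X$. The same holds for $q'$.
\end{itemize}

Consider a Radon partition of $a^-,a^+,q,q'$. The cuts and the first fact exclude all partitions except those in which $q$ or $q'$ lies in the triangle of the other three points. The two cases differ by exchanging the two lists, so suppose that $q'$ lies in the triangle $a^-qa^+$.

In each list take a convex combination of the two cuts adjacent to $q'$ which vanishes at $q'$. With suitable signs we get affine coordinates on $\Pi_X$ with origin $q'$, in which $a^+$ has signs $(+,+)$, $a^-$ has signs $(-,-)$, and both $q$ and $f$ have signs $(+,-)$. The origin lies in the triangle $a^-qa^+$, so $a$ meets the closed quadrant $(-,+)$. Then the triangle $a^-fa^+$ meets all four closed quadrants, and hence contains $q'$. This contradicts the second fact. \qed

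\end{document}
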